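\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathbb K}
\newcommand{\W}{\mathcal W}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Non-compactness of Einstein manifolds]{Non-compactness of conformally compact and closed Einstein manifolds in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that compactness fails for conformally compact Einstein metrics on the $4$-ball when no sign is imposed on the conformal infinity. Each conformal class in an open set on $\mathbb S^3$ has infinitely many fillings on the ball, and these degenerate to a cusp. By closing up the conformal infinity of a related example, we obtain a closed $4$-manifold whose moduli space of Einstein metrics has infinitely many connected components.
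\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be the interior of a compact $4$-manifold with boundary. A metric $g^+$ on $X$ with $Ric=-3g^+$ is \emph{conformally compact Einstein} (CCE) if $\rho^2g^+$ extends to a metric on $\bar X$ for a defining function $\rho$. The induced conformal class on $\partial X$ is its \emph{conformal infinity}. The compactness problem asks whether a family of CCE metrics on $X$ is compact as soon as its conformal infinities are. This is the closedness half of the continuity method for finding fillings, and the basic case is $X=B^4$.

The problem goes back to Anderson \cite{An4}. Chang and Ge \cite{CG} proved compactness on homology balls under hypotheses on Yamabe constants and on the non-local term in the expansion of $g^+$; see also \cite{CGQ,CG2}. Recently Loren \cite{Lo} and Mazurowski--Wang--Yao--Zhou \cite{MWYZ} carried the continuity method through for classes of positive Yamabe type on $\mathbb S^3$. All these results need a conformal infinity of non-negative type.

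Without a sign condition, cusps may form. Examples were obtained by Dehn filling in \cite{An1,Cr,LL}. In these the group $\Z^3$ of the cusp injects into the fundamental group of the limit, and different fillings kill different elements of it. Anderson \cite{An2} proposed the conjecture that cusps cannot form on the $4$-ball. Alvarado--Ozuch--Santiago \cite{AOS} found cusps on the ball, but theirs reach the conformal infinity, which degenerates with them. Our first result is that cusps form on the ball even when the conformal infinity is fixed.

\begin{theo}\label{ball}
There is a non-empty $C^\infty$-open set of metrics $h$ on $\mathbb S^3$ for which $[h]$ is the conformal infinity of infinitely many pairwise non-isometric CCE metrics $g_j^+$ on $B^4$. Moreover:
\begin{enumerate}
\item the $g_j^+$ have uniformly bounded curvature, and $\inf_x\vol B_{g_j^+}(x,1)\to0$;
\item they converge in the pointed smooth sense to a complete Einstein manifold with one conformally compact end and one cusp;
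\item for no choice of defining functions and diffeomorphisms does a subsequence of $\rho_j^2g_j^+$ converge in $C^3$ to a metric on $\bar B^4$.
\end{enumerate}
\end{theo}

The corresponding question for a closed $4$-manifold is whether its moduli space of Einstein metrics has finitely many components; see \cite{An5,CT} for the degeneration theory behind it. In higher dimensions there can be infinitely many \cite{WZ,Bo}. To our knowledge the four-dimensional case has remained open. Our second result settles it.

\begin{theo}\label{closed}
There is a closed, connected, oriented smooth $4$-manifold $W$ carrying metrics $g_j$, $j\ge1$, with $Ric_{g_j}=-3g_j$ and
$$
\vol(W,g_1)<\vol(W,g_2)<\cdots,\qquad \lim_j\vol(W,g_j)<\infty .
$$
Each $g_j$ is an isolated point of the moduli space of Einstein metrics on $W$. In particular, this moduli space has infinitely many connected components.
\end{theo}

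\begin{coro}\label{cor}
In dimension $4$, and in each dimension $n\ge6$, there is a closed manifold on which the critical values of the normalized Einstein--Hilbert functional accumulate at a negative number.
\end{coro}

\begin{rema}
By the volume bound of Li--Qing--Shi \cite{LQS}, the classes in Theorem \ref{ball} are not of positive Yamabe type. The theorem does not decide whether every conformal class on $\mathbb S^3$ has a filling.
\end{rema}

Both theorems come from a cusped Einstein manifold with infinitely many \emph{diffeomorphic} Dehn fillings. To build it, we attach a handle at conformal infinity which makes a curve of the cusp bound a disc. The handle carries a black hole metric whose horizon has slowly varying curvature. For Theorem \ref{closed} we must then cap off a conformal infinity that is not conformally flat. We approximate it by a conformally flat cone structure, and assemble a cap from arithmetic hyperbolic manifolds, one for each cell.

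Several tools are borrowed. Einstein Dehn filling is due to Anderson \cite{An3} and Bamler \cite{Ba}, and Li--Liu \cite{LL} applied it to non-hyperbolic cusped metrics. Gluing at points of the conformal infinity is due to Mazzeo--Pacard \cite{MP}. Fine--Premoselli \cite{FP} resolved cone singularities by black hole metrics. From Hamenst\"adt--J\"ackel we take exponentially weighted integral norms \cite{HJ1}, which go back to Tian, and the use of subgroup separability to enlarge tubes \cite{HJ2}. Gluing different arithmetic manifolds along a common hypersurface is the idea of Gromov--Piatetski-Shapiro \cite{GPS}.

Section 2 contains a stability inequality and the model metrics. In Section 3 we perturb approximate solutions to Einstein metrics and fill their cusps. Handles are attached in Section 4, and the conformal infinity is closed in Section 5. The results above are proved in Section 6.

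\section{Some basic calculus}

We fix a smooth non-increasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. An estimate $O(\cdot)$ for a smooth tensor includes any fixed number of its covariant derivatives.

For a metric $g$ in dimension $4$, put
$$
E=E_g=Ric+3g,\qquad L=\nabla^*\nabla-2\mathring R,
$$
where $\mathring R$ is the action of the curvature on symmetric $2$-tensors, with $\mathring Rg=Ric$. Let $a(x)$ be the largest eigenvalue of $\mathring R$ at $x$. For a vector field $Z$ define
$$
q(Z)=15-9a+2(\dv Z-|Z|^2).
$$
A hyperbolic metric has $a=1$ and $q(0)=6$.

\begin{lemm}\label{stab}
For every compactly supported symmetric $2$-tensor $w$,
$$
7\int\langle Lw,w\rangle\ge\int\big(q(Z)-5|E|\big)|w|^2 .
$$
\end{lemm}

\begin{proof}
Integrating $|\nabla_kw_{ij}-\nabla_iw_{kj}|^2\ge0$ by parts gives Koiso's inequality \cite{Ko}
$$
\int|\nabla w|^2\ge\int\langle\mathring Rw,w\rangle+(3-|E|)|w|^2 .
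$$
Integrating $|\nabla w+Z\otimes w|^2\ge0$ gives $\int|\nabla w|^2\ge\int(\dv Z-|Z|^2)|w|^2$. Add five times the first inequality to twice the second.
\end{proof}

Let $(F,g_F)$ be a surface of constant curvature $k\in[-4,\frac1{100}]$. Put
$$
r_k=\tfrac13\big(1+\sqrt{1-3k}\big),\qquad m=r_k^2(1-r_k),\qquad V=r^2+k-\frac{2m}r .
$$
Then $k=2r_k-3r_k^2$ and $0.66<r_k<\frac53$. Also $V(r_k)=0$, $V'(r_k)=2$, and $V>0$ for $r>r_k$. Hence the \emph{black hole metric}
\begin{equation}\label{bh}
\frac{dr^2}V+V\,d\theta^2+r^2g_F=dt^2+r_t^2\,d\theta^2+r^2g_F,\qquad \theta\in\R/2\pi\Z,
\end{equation}
is smooth on $\R^2\times F$. Here $t$ is the distance to $\{r=r_k\}$, and $r=r(t,k)$ is smooth and even in $t$. Put $\rho=e^{-t}$. Integrating $dt=dr/\sqrt V$ shows that $\rho r$ and $\rho r_t$ are smooth positive functions of $(\rho,k)$ near $\rho=0$, and that their $\rho$-derivatives vanish at $\rho=0$.

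Let $\mu=m/r^3$. The curvature operator of \eqref{bh} is diagonal. The two factors have sectional curvature $-1+2\mu$ and the mixed planes have $-1-\mu$. Thus $E=0$ and $a=\max(1+4\mu,1-2\mu)$.

\begin{lemm}\label{model}
The field $Z_0=3\nabla\log r$ satisfies $|Z_0|\le3.1$ and $q(Z_0)\ge5.7$. For a function $0\le\zeta\le1$,
\begin{equation}\label{cut}
q(\zeta Z_0)\ge5.7-36(1-\zeta)|\mu|-2|Z_0\zeta| .
\end{equation}
In particular $q(\chi(t/D)Z_0)\ge5.5$ for large $D$, uniformly in $k$.
\end{lemm}

\begin{proof}
We have $|Z_0|^2=9V/r^2$, which gives the first bound, and $\dv Z_0-|Z_0|^2=18\mu-6k/r^2$. If $m\ge0$, then $q(Z_0)=6-12k/r^2\ge5.7$. If $m<0$, then $k<0$ and
$$
q(Z_0)=6+r^{-3}(54m-12kr)\ge6+r^{-3}r_k^2(30-18r_k)\ge6 .
$$
Finally, $q(\zeta Z_0)\ge\zeta q(Z_0)+(1-\zeta)q(0)+2Z_0\zeta$ and $q(0)\ge6-36|\mu|$.
\end{proof}

For large $r_1$, the \emph{black hole truncated at $r_1$} is obtained by replacing $m$ with $m\chi(r/r_1)$ in $V$. It satisfies
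\begin{equation}\label{trunc}
E=O(r_1^{-3})\ \text{ on }\{r_1\le r\le2r_1\},\qquad E=0\ \text{ elsewhere}.
\end{equation}
It is hyperbolic for $r\ge2r_1$. If $k=0$ it is a cusp metric there. If $k=-c^2<0$, the substitution $r=c\cosh\varrho$ turns it into
\begin{equation}\label{cone}
d\varrho^2+c^2\sinh^2\!\varrho\,d\theta^2+\cosh^2\!\varrho\;c^2g_F ,
\end{equation}
the metric with cone angle $2\pi c$ along the hyperbolic surface $(F,c^2g_F)$. So truncated black holes resolve every cone angle in $(0,4\pi]$.

\section{Perturbation and Dehn filling}

\subsection{Statement of the result}

Fix a flat torus $(T^3,b)$. We consider complete manifolds $(N,g)$ with finitely many ends, of two kinds:
\begin{itemize}
\item at most two \emph{cusps} $\big((0,\infty)\times T^3,\ ds^2+e^{-2s}b\big)$;
\item smoothly conformally compact ends on which $E=O(\rho^2)$.
\end{itemize}
In the normal form $g=\rho^{-2}(d\rho^2+h_\rho)$, the last condition means $h_\rho=h_0+O(\rho^2)$. It implies $E\in L^2$. Let $N^0$ be the complement of the cusps, and set $s=0$ on $N^0$. Put
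$$
\beta=\tfrac45,\qquad v(x)=\vol B(x,1),\qquad
[f]=\sup_{x\in N^0}v(x)^{-1/2}\big\|e^{-\beta d(x,\cdot)}f\big\|_{L^2}.
$$
Let $\Lambda$ be a constant larger than the supremum of $|\nabla^jRm|$, $j\le4$, over all the metrics \eqref{bh}.

\begin{defi}
Such a manifold is \emph{$\varepsilon$-admissible} if
\begin{enumerate}
\item[(A1)] $\sup|\nabla^jRm|<\Lambda$ for $j\le4$;
\item[(A2)] some compactly supported $Z$ satisfies $\sup|Z|<4$ and $\inf q(Z)>5$;
\item[(A3)] $\|E\|_{C^1}<\varepsilon$, $[E]<\varepsilon$ and $[\mathbf 1_{N\setminus N^0}]<\Lambda$.
\end{enumerate}
\end{defi}

For a primitive $\gamma\in\pi_1(T^3)$, the Dehn filling $N(\gamma)$ is obtained by replacing each cusp with $D^2\times T^2$ so that $\partial D^2$ represents $\gamma$.

\begin{theo}\label{fill}
There is $\varepsilon=\varepsilon(\Lambda,b)>0$ with the following property. Let $(N,g)$ be connected and $\varepsilon$-admissible, with at least one cusp, and with $E=O(\rho^3)$ on its conformally compact ends. Then $N$ carries a complete metric $g_\infty$ with $E=0$ which is asymptotic on each cusp to $ds^2+e^{-2s}b'$ for some flat $b'$. For all long enough $\gamma$, $N(\gamma)$ carries a metric $g_\gamma$ with $E=0$ and $L\ge\frac23$. As $|\gamma|\to\infty$:
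\begin{enumerate}
\item the curvature of $g_\gamma$ stays bounded, $g_\gamma\to g_\infty$ smoothly on compact subsets of $N$, and $\inf v\to0$;
\item if $N$ has conformally compact ends, then $g_\gamma$ is CCE and has the same conformal infinity as $g$;
\item if it has none, then
$$
\vol(g_\gamma)=\vol(g_\infty)-\Big(\frac4{81}+o(1)\Big)\sum_{\rm cusps}\Big(\frac{2\pi}{|\gamma|_{b'}}\Big)^3\vol(T^3,b').
$$
\end{enumerate}
\end{theo}

\subsection{Proof of Theorem \ref{fill}}

H\"older norms are measured after lifting by the exponential map to balls of a fixed small radius.

\medskip
\noindent{\bf Step 1.} \emph{Linear estimates.}
Consider a complete metric with $|\nabla^jRm|$ bounded for $j\le4$, with $q(Z)\ge4.9$ and $|E|\le\frac1{25}$. By Lemma \ref{stab}, $L\ge\frac23$, so $L$ is invertible on $L^2$. Call a function $\phi$ a \emph{weight} if it is $\beta$-Lipschitz and bounded above. For $f\in L^2$ and $w=L^{-1}f$,
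$$
\int\langle f,e^{2\phi}w\rangle=\int\langle L(e^\phi w),e^\phi w\rangle-|\nabla\phi|^2|e^\phi w|^2\ge\Big(\frac23-\frac{16}{25}\Big)\int|e^\phi w|^2 .
$$
It follows that
\begin{equation}\label{agmon}
\|e^\phi w\|_{L^2}+\|e^\phi\nabla w\|_{L^2}\le C\|e^\phi f\|_{L^2}.
\end{equation}
On a small ball, $\exp_x$ has multiplicity at most $C/v(x)$. The interior estimate for the lifted equation therefore bounds the $C^{2,\alpha}$ norm of $w$ near $x$ by
\begin{equation}\label{local}
C\big(\|f\|_{C^\alpha(B(x,1))}+v(x)^{-1/2}\|w\|_{L^2(B(x,1))}\big).
\end{equation}
These constants depend only on the curvature bounds.

\medskip
\noindent{\bf Step 2.} \emph{The gauged equation.}
Put $\omega=\delta_gw+\frac12d\,\mathrm{tr}_gw$ and
$$
\Psi_g(w)=E_{g+w}+\delta^*_{g+w}\omega=E+\tfrac12Lw+E*w+Q(w).
$$
Suppose $\Psi_g(w)=0$, with $w$ small in $C^{2,\alpha}$. Then $w$ is smooth, and the Bianchi identity for $g+w$ gives $\nabla^*\nabla\omega=Ric(\omega)$. As $Ric\le-2$, we get $\triangle|\omega|^2\ge4|\omega|^2$. Since $\omega$ is bounded, it vanishes by the Omori--Yau maximum principle. So $g+w$ is Einstein.

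For a family $\W$ of weights put $\|f\|_\W=\sup_{\phi\in\W}\|e^\phi f\|_{L^2}$ and
$$
\|f\|_0=\|f\|_{C^\alpha}+\|f\|_\W,\qquad \|w\|_2=\|w\|_{C^{2,\alpha}}+\|w\|_\W+\|\nabla w\|_\W .
$$
The term $Q$ is a sum of expressions $w*\nabla^2w$, $\nabla w*\nabla w$ and $w*w$ with coefficients smooth in $w$. In each we measure a factor $w$ or $\nabla w$ in $\|\cdot\|_\W$ and the other factors in the supremum norm. For small $w,w'$ this gives
\begin{equation}\label{quad}
\|Q(w)-Q(w')\|_0\le C(\|w\|_2+\|w'\|_2)\|w-w'\|_2 ,
\end{equation}
with $C$ independent of $\W$.

Let $\{\rho<\rho_0\}$ be a collar of the conformal infinity. We will always include in $\W$ the weights
$$
\phi_n=\min\big(n,\tfrac12\log^+(\rho_0/\rho)\big)-A,\qquad n\ge0,
$$
which equal $-A$ off the collar. Since $E=O(\rho^3)$, their contribution to $\|E\|_\W$ is as small as we wish when $A$ is large.

\medskip
\noindent{\bf Step 3.} \emph{The cusped metric.}
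Let $\W$ consist of the $\phi_n$ and the functions $-\beta d(x,\cdot)-\frac12\log v(x)$, $x\in N^0$. By (A3) we may assume $\|E\|_\W<\varepsilon$ and $\|\mathbf 1_{N\setminus N^0}\|_\W<\Lambda$. In this step we multiply the local H\"older norms in $\|\cdot\|_0$ and $\|\cdot\|_2$ by $e^{s/2}$. Given a constant $b$-trace-free symmetric form $\xi$ for each cusp, put $\tilde\xi=(1-\chi(s))e^{-2s}\xi$. This tensor is trace-free and divergence-free.

We claim that if $\|f\|_0\le1$, then
\begin{equation}\label{split}
L^{-1}f=\tilde\xi+w,\qquad |\xi|+\|w\|_2\le C(\Lambda,b).
\end{equation}
Write $H=L^{-1}f$. On the cusps $v\ge ce^{-3s}$. So \eqref{agmon} and \eqref{local} bound $H$ in $C^{2,\alpha}$ on $N^0$ and give $|H|\le Ce^{2.3s}$ on the cusps. Let $\bar H$ be the average of $H$ under the translations of $T^3$. Its components in an invariant orthonormal frame satisfy
$$
|-\psi''+3\psi'+c\,\psi|\le Ce^{-s/2}.
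$$
Here $c=0$ for the trace-free tangential part, $c=4$ for the mixed part, and $c=6$ for the two remaining components. The characteristic exponents are $\{0,3\}$, $\{-1,4\}$ and $\frac12(3\pm\sqrt{33})$. The positive ones exceed $2.3$ and the negative ones are below $-\frac12$. Hence $|\bar H-\tilde\xi|\le Ce^{-s/2}$ for a unique $\xi$, and $|\xi|\le C$.

Let $M(s)$ be the supremum of $|H-\bar H|$ on the torus at depth $s$. That torus has diameter at most $Ce^{-s}$, and $H-\bar H$ has mean zero on it. The interior gradient estimate on the universal cover gives
$$
M(s)\le Ce^{-s}\Big(1+\sup_{|s'-s|\le1}M(s')\Big).
$$
Three iterations yield $M(s)\le Ce^{-s/2}$. Schauder estimates and \eqref{agmon} now prove \eqref{split}.

We solve $\Psi_{g+\tilde\xi}(w)=0$ for $(\xi,w)$. The left side is $E+\frac12L(\tilde\xi+w)+E*w$ plus a quadratic remainder. As $g+\tilde\xi$ is hyperbolic for $s\ge2$, the remainder terms that contain only $\xi$ are supported in $\{1\le s\le2\}$. The other terms containing $\xi$ are supported in the cusps and have a factor $\nabla^jw$, $j\le2$. So the remainder satisfies the analogue of \eqref{quad}. By \eqref{split} and the contraction principle, for small $\varepsilon$ there is a solution with $|\xi|+\|w\|_2\le C\varepsilon$.

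The metric $g_\infty=g+\tilde\xi+w$ is Einstein and has $q(Z)>4.95$. By elliptic regularity, on each cusp
$$
g_\infty=ds^2+e^{-2s}b'+O(e^{-s/2}),\qquad b'=b+\xi .
$$
From now on constants may depend on $g_\infty$.

\medskip
\noindent{\bf Step 4.} \emph{Filling.}
On a cusp put $\lambda=|\gamma|_{b'}/2\pi$. If there are two cusps, their values of $\lambda$ are comparable. Choose linear coordinates with $b'=\lambda^2(d\theta^2+|dx|^2)$ in which $\gamma$ is the translation $\theta\mapsto\theta+2\pi$. With $r=\lambda e^{-s}$, the hyperbolic cusp metric is $r^{-2}dr^2+r^2(d\theta^2+|dx|^2)$.

Let $r_1=\lambda^{1/10}$. Cut off $w$ on $\{2r_1\le r\le4r_1\}$, where it is $O(\lambda^{-9/20})$, to get a metric $g'$ that is hyperbolic for $r\le2r_1$. The group $\pi_1(T^3)/\langle\gamma\rangle$ acts freely and isometrically on the black hole over the flat plane, truncated at $r_1$. Replace $\{r\le2r_1\}$ by the corresponding part of the quotient. This gives a metric $g''$ on $N(\gamma)$.

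By Lemma \ref{model}, Step 1 applies to $g''$ with uniform constants. By \eqref{trunc}, $E_{g''}=O(\lambda^{-3/10})$, and its support has volume at most $C(r_1/\lambda)^3$. Thus
$$
\|E_{g''}\|_{L^2}^2\le C\lambda^{-33/10}.
$$
The level tori have bounded diameter, so $\inf v$ is comparable to $\lambda^{-3}$. Let $\W$ consist of the $\phi_n$ and the constant $\frac32\log\lambda$. Then $\|L^{-1}f\|_2\le C\|f\|_0$ by Step 1, and $\|E_{g''}\|_0\le C\lambda^{-3/20}$. By \eqref{quad} we obtain an Einstein metric $g_\gamma=g''+w'$ with
\begin{equation}\label{wprime}
\|w'\|_{C^{2,\alpha}}\le C\lambda^{-3/20},\qquad \|w'\|_{H^1}^2\le C\lambda^{-33/10}.
\end{equation}
Lemma \ref{stab} gives $L\ge\frac23$ for $g_\gamma$, and (1) follows.

\medskip
\noindent{\bf Step 5.} \emph{Regularity at conformal infinity.}
The weights $\phi_n$ give $\rho^{-1/2}w\in L^2$, so $w=O(\rho^{1/2})$ by interior estimates. We use Lee's regularity theorem for $L$ on an asymptotically hyperbolic end \cite[Theorem C and Proposition 6.5]{Le}: if $w=O(\rho^\nu)$ and $Lw=O(\rho^{\nu'})$ with $0<\nu<\nu'<3$, then $w=O(\rho^{\nu'})$. Our equation gives $Lw=O(\rho^3+\rho^{2\nu})$. Iterating, we get $w=O(\rho^{5/2})$. The same argument then applies to $w'$.

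So $g_\gamma$ has a $C^2$ compactification with the smooth boundary metric $h_0$. By \cite[Theorem A]{CDLS}, such an Einstein metric in dimension $4$ is smoothly conformally compact after a change of collar fixing the boundary. This proves (2).

\medskip
\noindent{\bf Step 6.} \emph{The volume.}
Let $\mathcal S(g)=\int(R_g+6)\,dv_g$. A metric with $E=0$ is critical for $\mathcal S$ and has $\mathcal S=-6\vol$. The second variation is bounded by a multiple of the squared $H^1$ norm. Hence \eqref{wprime} and $\|g'-g_\infty\|_{H^1}^2\le C\lambda^{-36/10}$ give
$$
\mathcal S(g_\gamma)-\mathcal S(g_\infty)=\mathcal S(g'')-\mathcal S(g')+o(\lambda^{-3}).
$$
On the truncated black hole the volume form is $r^2dr\,d\theta\,dx$, and $r^2(R+12)=2\big(mr\chi(r/r_1)\big)''$. Here $r\ge r_0=\frac23$ and $2m=r_0^3$. So each cusp contributes
$$
(-2m+2r_0^3)\,\lambda^{-3}\vol(T^3,b')=\tfrac8{27}\lambda^{-3}\vol(T^3,b')
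$$
to $\mathcal S(g'')-\mathcal S(g')$. This proves (3). \qed

\section{Attaching handles at conformal infinity}

We first show that admissibility survives changes made far enough out.

\begin{lemm}\label{far}
Let $(N,g)$ be $\varepsilon$-admissible and let $v_0>0$. There are a compact set $K\subset N$ and $\eta>0$ with the following property. Let $(N',g')$ have ends as in Section 3. Suppose it consists of one or two disjoint isometric copies of an open subset of $N$ containing $K$ and the cusps, together with a new part $\mathcal N$ without cusps. Suppose also that:
\begin{enumerate}
\item $v\ge v_0$ outside the cusps;
\item {\rm(A1)} and {\rm(A2)} hold on $\mathcal N$, with a field supported in $\mathcal N$;
\item $\|E\|_{C^1(\mathcal N)}\le\eta$, and $\|e^{-\beta d(x,\cdot)}E\|_{L^2(\mathcal N)}\le\eta$ for all $x\in N'$.
\end{enumerate}
Then $(N',g')$ is $\varepsilon$-admissible.
\end{lemm}

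\begin{proof}
Let $f$ be $|E_g|$ or $\mathbf 1_{N\setminus N^0}$. Both are in $L^2$. Choose a compact $K_0\supset\operatorname{supp}Z$ with $\|f\|_{L^2(N\setminus K_0)}\le\eta$, and then $R\ge1$ with $e^{-\beta R}\|f\|_{L^2}\le\eta$. Let $K$ be the closed $3R$-neighborhood of $K_0$.

A point $x\in N'$ lies within distance $R$ of at most one copy of $K_0$. If it does, then $v(x)$ and all distances less than $R$ from $x$ are the same as in $N$. So each of the two brackets in (A3) increases by at most $Cv_0^{-1/2}\eta$. For small $\eta$ the strict inequalities persist.
\end{proof}

Call a closed curve in the conformal infinity \emph{straight, of length $\ell$}, if it is the curve $\{\rho=0,\ y=0\}$ in coordinates in which
\begin{equation}\label{straight}
g=\rho^{-2}(d\rho^2+dx^2+|dy|^2),\qquad x\in\R/\ell\Z,\quad y\in\R^2 .
\end{equation}
The coordinate $y$ frames the curve.

\begin{prop}\label{handle}
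Let $(N,g)$ be $\varepsilon$-admissible. Attach $\bar D^2\times F$ to its compactification along $\bar D^2\times\partial F$, using these framings. Here $F$ is either a disc attached along one straight curve, or an annulus attached along two disjoint straight curves of equal length.

Then the resulting manifold has an $\varepsilon$-admissible metric equal to $g$ away from the curves. Over the handle this metric is invariant under the rotations of $F$, and its conformal infinity is $[d\theta^2+g_F]$ with $g_F=ds^2+f(s)^2dx^2$.
\end{prop}

\begin{proof}
Write $\rho=u/\cosh t$ and $y=u\tanh t\,(\cos\theta,\sin\theta)$. Then \eqref{straight} becomes
$$
dt^2+\sinh^2\!t\,d\theta^2+\cosh^2\!t\;u^{-2}(du^2+dx^2),
$$
which is \eqref{bh} with $k=-1$. Fix a small $\tau$. We will replace the region $\{u\le\tau\}$. With $s=\log(\tau/u)$, its base metric is $ds^2+\tau^{-2}e^{2s}dx^2$.

\medskip
\noindent{\bf Step 1.} \emph{The surface.}
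For large $D$ define $f$ by $f(0)=1/\tau$ and $f'/f=\chi(s/D)$. The metric $ds^2+f^2dx^2$ is the old one for $s\le D$. For $s\ge2D$ it is a flat cylinder of circumference at least $\ell e^D/\tau$. To get an annulus, reflect across $s=3D$. To get a disc, close the cylinder with a rescaled copy of a fixed convex rotationally symmetric cap. The Gauss curvature $\kappa=-f''/f$ satisfies
$$
-1\le\kappa\le C/D,\qquad |\nabla^j\kappa|\le C_j/D\quad(j\ge1).
$$

\noindent{\bf Step 2.} \emph{The metric.}
On $\R^2\times F$ put
$$
G=dt^2+r_t(t,\kappa)^2d\theta^2+r(t,\kappa)^2g_F .
$$
This equals $g$ near $\R^2\times\partial F$. Over a unit disc of $F$, use normal coordinates to compare $G$ with the black hole whose $k$ is the value of $\kappa$ at the center. For $t\le2$ the two differ by $O(1/D)$.

For $t\ge1$ put $\rho=e^{-t}$ and $\bar G=\rho^2G$. Then
$$
E_G=Ric_{\bar G}+\rho^{-1}\big(2\bar\nabla^2\rho+(\bar\triangle\rho)\bar G\big).
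$$
The two compactified metrics differ by $O(1/D)$ in every $C^j$ norm up to $\rho=0$, and both have vanishing $\rho$-derivative there. Hence, in the norm of $G$,
\begin{equation}\label{herr}
E_G=O(D^{-1}e^{-2t}).
\end{equation}
The comparison also gives (A1), and a lower bound for $v$ independent of $\tau$ and $D$.

Let $s$ now denote the distance to $\partial F$, and take
$$
Z=(1-\chi(s))\,\chi(t/D)\,3(r_t/r)\,\partial_t .
$$
Then $\dv Z$ and $|Z|$ are given by the same formulas as in the model, while $a$ changes by $O(1/D)$. Since $Zs=0$, and $\mu=0$ for $s\le D$, \eqref{cut} gives (A2) for large $D$.

\medskip
\noindent{\bf Step 3.} \emph{The weighted error.}
As $r>0.66$, a path in the handle is at least $0.66$ times as long as its projection to $F$. A path leaving the handle projects to one that reaches $\partial F$. Put $\beta'=1.32\,\beta$, so that $\beta'>1$. The volume form of $G$ is at most $Ce^{3t}dt\,d\theta\,dv_F$. So \eqref{herr} gives, for any point $x_0$,
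$$
\int_{\R^2\times F}e^{-2\beta d(x_0,\cdot)}|E|^2\le\frac C{D^2}\Big(\sup_{z\in F}\int_Fe^{-\beta'd_F(z,\cdot)}+\int_Fe^{-\beta's}\Big).
$$
Extend $F$ to a complete surface by hyperbolic cusps. As $\kappa\ge-1$, Bishop's comparison theorem bounds the first integral by a universal constant. The level sets of $s$ have length at most $2\ell e^s/\tau$, so the second is at most $C\ell/\tau$.

Now choose $\tau$ so that $\{u\le\tau\}$ misses the set $K$ of Lemma \ref{far}, and then take $D$ large.
\end{proof}

\section{Closing the conformal infinity}

\subsection{Statement of the result}

\begin{prop}\label{close}
Let $(N,g)$ be connected, oriented and $\varepsilon$-admissible. Suppose its conformal infinity is $(B\times\R/2\pi\Z,[g_B+d\theta^2])$, where $(B,g_B)$ is any closed oriented Riemannian surface. Then there is a connected, oriented, $\varepsilon$-admissible manifold which is the union of a compact set and one or two copies of $N$ minus a collar of its conformal infinity. The collar can be taken arbitrarily thin.
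\end{prop}

Let $\K=\mathbb Q(\sqrt2)$. Consider a quadratic space over $\K$ of signature $(n,1)$ whose Galois conjugate is definite. Its integral isometries act cocompactly on $\HH^n$. We call $\Gamma\backslash\HH^n$ \emph{standard} if $\Gamma$ is a torsion-free, orientation-preserving subgroup of finite index in this group. We need the following theorem of Bergeron--Haglund--Wise \cite{BHW}, stated in Scott's topological form \cite{Sc}.

\begin{lemm}\label{sep}
Suppose a convex cocompact (equivalently, conformally compact) hyperbolic manifold $Y$ covers a standard manifold $M$. Then each compact subset of $Y$ embeds in an intermediate finite cover of $M$.
\end{lemm}

\subsection{Approximation by a hyperbolic cone manifold}\label{approx}

\noindent{\bf Step 1.} \emph{A cone surface.}
For small $\delta$, triangulate $B$ by geodesic triangles with sides comparable to $\delta$ and angles bounded below, uniformly in $\delta$ (see \cite{CMS}). The field $\K$ is dense in $\R^2$ under its two embeddings. So we can change the length of each edge $pp'$ by $O(\delta^3)$ to a number $l_{pp'}$ such that $\cosh l_{pp'}$ lies in $\K$ and has conjugate in $(-\frac14,\frac14)$.

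Replace each triangle by the hyperbolic triangle $\Delta$ with these sides. The angles change by $O(\delta^2)$. We get a hyperbolic cone surface $(B_\delta,g_\delta)$. Near a vertex $p$,
$$
g_\delta=d\sigma^2+c_p^2\sinh^2\!\sigma\,d\varphi^2,\qquad\varphi\in\R/2\pi\Z,\qquad c_p=1+O(\delta^2).
$$
These polar coordinates define a smooth structure. Fix $c_0>0$, independent of $\delta$, so that the discs $\{\sigma\le3c_0\delta\}$ are disjoint and miss the opposite sides. Let $\tilde g_\delta$ be the smooth metric obtained by replacing $c_p$ with $c_p+(1-c_p)\chi(\sigma/c_0\delta)$.

After lengths are divided by $\delta$, both $g_B$ and $\tilde g_\delta$ have curvature $O(\delta^2)$. Normal coordinates at corresponding vertices then give maps near each star that are isometric, and match the vertices, up to $O(\delta^2)$. On overlaps these maps agree up to $O(\delta^2)$. Patching them by a partition of unity identifies $B$ with $B_\delta$ so that
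\begin{equation}\label{regge}
\delta^{-2}\tilde g_\delta=\delta^{-2}g_B+O(\delta^2),
\end{equation}
with norms and derivatives taken in $\delta^{-2}g_B$.

On $B_\delta\times\HH^2$ consider
\begin{equation}\label{gC}
g_C=dt^2+\sinh^2\!t\,d\theta^2+\cosh^2\!t\;g_\delta .
\end{equation}
It is hyperbolic, with cone angle $2\pi c_p$ along $H_p=\{p\}\times\HH^2$. Let $\varrho$ be the distance of a point to $H_p$, and let $\tau$ be the distance in $H_p$ from its foot point to the origin. Then
\begin{equation}\label{fermi}
\sinh\varrho=\cosh t\sinh\sigma,\qquad\tanh\tau=\tanh t/\cosh\sigma .
\end{equation}
Put $t_0=\log(A_0/\delta)$, with $A_0$ fixed so that $\varrho\ge1$ whenever $t\ge t_0$ and $\sigma\ge c_0\delta$.

\medskip
\noindent{\bf Step 2.} \emph{Making the cone loci compact.}
To a triangle $\Delta$ attach the quadratic space
$$
U_\Delta=\Big(\bigoplus_{p\in\Delta}\K e_p\Big)\perp\K^2,\qquad
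\langle e_p,e_p\rangle=-1,\quad\langle e_p,e_{p'}\rangle=-\cosh l_{pp'},
$$
with the form $\sqrt2(x_1^2+x_2^2)$ on $\K^2$. It has signature $(4,1)$, and its conjugate is negative definite. Its hyperbolic space is $\HH^4_\Delta=P_\Delta\times\HH^2$, with a metric of the form \eqref{gC}, where $P_\Delta$ is the hyperbolic plane containing $\Delta$. Fix a standard quotient $M_\Delta=\Gamma_\Delta\backslash\HH^4_\Delta$.

Let $U\subset U_\Delta$ be a $\K$-subspace of signature $(n,1)$, and extend isometries of $U$ by the identity on $U^\perp$. Then a finite index subgroup of the integral isometries of $U$ lies in $\Gamma_\Delta$.

By \eqref{fermi}, we can fix $T>t_0+2$ so large that
$$
\Omega_p=\{\tau\ge T\}=(H_p\setminus B_T)\times\R^2
$$
lies in $\{\sigma<c_0\delta,\ t\ge T\}$. Here $B_T$ is the disc of radius $T$, and the product refers to Fermi coordinates. The spaces $\K e_p\perp\K^2$ are all the same. By residual finiteness they have a standard quotient $\Sigma$ with injectivity radius greater than $T+2$ whose group lies in $\Gamma_\Delta$ for every pair $p\in\Delta$.

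Replace each $\Omega_p$ by $(\Sigma\setminus B_T)\times\R^2$, with the same warped product metric. This turns $B_\delta\times\HH^2$ into a hyperbolic cone manifold $(\mathcal C,g_C)$ whose cone loci are copies of the closed surface $\Sigma$.

\medskip
\noindent{\bf Step 3.} \emph{Joining $N$ to $\mathcal C$.}
For $c$ near $1$, write the black hole with $k=-c^2$ in a radial coordinate $\varrho$ with $r=c\cosh\varrho$ for $\varrho\ge1$. This can be done so that the resulting metric $\hat g_c$ depends smoothly on $c$, and $\hat g_1$ is the hyperbolic metric in Fermi coordinates. For $\varrho\ge1$ it differs from \eqref{cone} by $O(|c-1|e^{-3\varrho})$. On $\mathcal C\setminus\{t<t_0\}$ define the smooth metric
$$
g_1=g_C+\sum_p\chi(\sigma/c_0\delta)\,(\hat g_{c_p}-g_C),
$$
where the cut-off is $1$ on the new pieces. Its error is supported in the sets $\{c_0\delta\le\sigma\le2c_0\delta\}$, where it is $O(\delta^2(\delta e^t)^{-3})$. Hence
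$$
\int|E_{g_1}|^2\le C\int_{t_0}^\infty\delta^4(\delta e^t)^{-6}e^{3t}dt\le C\delta .
$$

Put the end of $N$ in normal form with $h_0=g_B+d\theta^2$ and $\rho=2e^{-t}$. On the layer $\{t_0\le t\le t_0+1\}$, both $g$ and $g_1$ differ from $dt^2+\sinh^2t\,d\theta^2+\cosh^2t\,g_B$ by $O(\delta^2)$. For $g$ this is because $\rho=O(\delta)$, and for $g_1$ it follows from \eqref{regge}. Interpolate from $g$ to $g_1$ across the layer. The layer has volume $O(\delta^{-3})$, so this adds $O(\delta)$ to $\int|E|^2$.

Finally, cut off $g_1-g_C$ at a very large value of $\varrho$. The cone loci are compact, so the error created is as small as we wish, both in $L^2$ and pointwise.

Call the result $N_1$. Its new part is locally $O(\delta^2)$-close to a hyperbolic metric, so (A1) and (A2) hold there with $Z=0$. Also $v$ is bounded below independently of $\delta$. By Lemma \ref{far}, $N_1$ is $\varepsilon$-admissible for small $\delta$. We fix such a $\delta$. Apart from its cusps, $N_1$ agrees with $\mathcal C$ outside compact sets.

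\subsection{Embedding in a closed cone manifold}

\begin{lemm}\label{embed}
For every compact $K\subset\mathcal C$ containing the cone loci and every $R>0$, there is a closed oriented hyperbolic cone manifold containing two disjoint copies of $K$ such that:
\begin{enumerate}
\item its other cone loci are copies of $\Sigma$, and they have tubes of radius $R$ of the form \eqref{cone}, disjoint from each other and from the copies of $K$;
\item their number is bounded, their angles lie in a finite subset of $(0,4\pi]$, and $v\ge v_1>0$, all independently of $K$ and $R$.
\end{enumerate}
\end{lemm}

\begin{proof}
\noindent{\bf Step 1.} \emph{Blocks and walls.}
In $\HH^4_\Delta$, replace the three sets $\Omega_p$ as above. We get a conformally compact hyperbolic manifold $Y_\Delta$. By the choice of $\Sigma$ it maps to $M_\Delta$ by a local isometry, hence covers it. The parts of the $Y_\Delta$ lying over the triangles fit together to form $\mathcal C$.

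In $P_\Delta$ draw the three sides of $\Delta$, and at both ends of each side draw the outward perpendicular ray. These nine arcs meet only at the vertices, and the rays have distinct ideal endpoints. At a vertex of angle $\alpha$ they bound wedges of angles
$$
\alpha,\qquad\pi/2,\qquad\pi-\alpha,\qquad\pi/2 .
$$
For each arc $e$, the set $e\times\HH^2$ becomes a properly embedded, two-sided, totally geodesic hypersurface $Y_e\subset Y_\Delta$. Its boundary is one copy of $\Sigma$ if $e$ is a ray, and two if $e$ is a side. Its ideal boundary is a closed surface, respectively $\Sigma$ or $\Sigma\#\Sigma$. The nine ideal surfaces are disjoint: in the new pieces they sit at different angles $\varphi$.

The line through $e$ is defined over $\K$. Choose a standard quotient $M_e$ of the corresponding $\HH^3$ whose group lies in $\Gamma_\Delta$ and contains the groups of the boundary surfaces of $Y_e$. If $e=\Delta\cap\Delta'$, then $Y_e$ is the same for both triangles. In that case we take the group of all isometries whose extensions lie in both $\Gamma_\Delta$ and $\Gamma_{\Delta'}$, and we make the next choice once for both.

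\medskip
\noindent{\bf Step 2.} \emph{Making the walls compact.}
Attach Fuchsian funnels to $\partial Y_e$. The result is a convex cocompact cover of $M_e$. Let $K_e$ be the $R'$-neighborhood of its convex core, with $R'>R$ large. By Lemma \ref{sep}, $K_e$ embeds in a finite cover of $M_e$.

Cut that cover along $\partial Y_e$, and let $J_e$ be the component containing $Y_e\cap K_e$. It is compact. Its totally geodesic boundary consists of $\partial Y_e$ and at most two more copies of $\Sigma$, which we call \emph{free}. The free components have disjoint collars of width $R'$ that miss $Y_e\cap K_e$. Let $\hat J_e$ be $J_e\setminus(Y_e\cap K_e)$ with Fuchsian funnels attached to the free components.

In half-space charts at infinity, $Y_e$ is a vertical hyperplane and its normal geodesics are half-circles. So for large $R'$ the normal exponential map embeds $(Y_e\setminus K_e)\times\R$ as a thin neighborhood of the ideal boundary of $Y_e$. The metric there is $dz^2+\cosh^2z\,g_{Y_e}$. These nine neighborhoods are disjoint and miss any prescribed compact set.

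Replace each of them by $\hat J_e\times\R$, with the same warped product. The result $Y'_\Delta$ is again conformally compact and hyperbolic. The local isometry to $M_\Delta$ extends over the new pieces through $M_e\times\R$. So $Y'_\Delta$ covers $M_\Delta$.

The manifold $Y'_\Delta$ contains the nine compact walls $J_e$, which meet only along the three vertex surfaces. Each free component has a tube of radius $R'$ inside $\hat J_e\times\R$. By Lemma \ref{sep}, a compact part of $Y'_\Delta$, as large as we wish, embeds in a finite cover $M'_\Delta$ of $M_\Delta$.

\medskip
\noindent{\bf Step 3.} \emph{Regluing.}
Slit each $M'_\Delta$ along its nine walls, that is, take the metric completion of their complement. Each wall gives two faces, which meet at the angle $2\pi$ along its free components.

For a side $e=\Delta\cap\Delta'$, call the face that looks into the triangle inner and the other one outer. Glue inner to inner and outer to outer, by the identity of $J_e$. The faces coming from the rays form the boundary of the resulting space. Double the space along this boundary.

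We obtain a closed hyperbolic cone manifold, oriented compatibly with $B\times\HH^2$. The angles around the copies of $\Sigma$ are as follows.
\begin{itemize}
\item The inner wedges at a vertex $p$ add up to $2\pi c_p$, as in $\mathcal C$.
\item The right-angled wedges are glued in fours, and leave no singularity.
\item A wedge between two rays is doubled, and gives the angle $2(\pi-\alpha)$.
\item At a free component two wedges of angle $2\pi$ are glued, and give $4\pi$.
\end{itemize}
All gluings are the identity on $\Sigma$, so the tubes have the form \eqref{cone}.

An arbitrarily large compact part of each slit $Y_\Delta$ has been kept. The parts over the triangles give the two copies of $K$. The region of $Y_\Delta$ between the two rays at a vertex is the product of $\Sigma$ with an infinite wedge. So the loci of the third kind have arbitrarily large tubes, and those of the fourth kind have them by Step 2. This proves (1), and the claims in (2) on number and angles.

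Finally, the walls lift into a locally finite, $\Gamma_\Delta$-invariant family of hyperplanes that does not depend on $K$ or $R$. By cocompactness, a ball of fixed small radius centered in a complementary region meets that region in a definite volume. This gives $v_1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{close}]
Apply Lemma \ref{embed} with $K$ large, and replace each copy of $K$ by the corresponding part of $N_1$. Replace each of the other tubes by a black hole truncated at $r_1$, where $r_1\to\infty$ as $R\to\infty$.

By \eqref{trunc}, the new errors are $O(r_1^{-3})$ and their squared $L^2$ norm is $O(r_1^{-3})$. Conditions (A1) and (A2) hold on the new part by Lemma \ref{model}. Outside the cusps, $v$ has a lower bound independent of $K$ and $R$. So Lemma \ref{far}, applied to $N_1$, shows that the result is $\varepsilon$-admissible for large $K$ and $R$. Take the component containing the first copy.
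\end{proof}

\section{Proof of the results in Section 1}

\begin{proof}[Proof of Theorem \ref{ball}]
\noindent{\bf Step 1.} \emph{A hyperbolic manifold.}
Let $Q$ be the complement of the figure-eight knot with its complete hyperbolic metric. Write its cusp as $T^2\times[1,\infty)$ with metric $u^{-2}(du^2+b_0)$. Let $Q_0$ be $Q$ truncated at $u=2$. Give $Q\times\R$ the hyperbolic metric $dt^2+\cosh^2t\,g_Q$. Over the cusp, the substitution $\rho=u/\cosh t$, $y=u\tanh t$ turns this into
$$
\rho^{-2}(d\rho^2+dy^2+b_0).
$$
Take the same metric on $T^2\times(\R/10\Z)\times(0,\infty)$. Remove $\{\rho^2+y^2<4\}$ and glue in $Q_0\times\R$. The result $Y$ is hyperbolic, with one $T^3$ cusp and one conformally compact end. For a suitable $\Lambda$ it is $\varepsilon$-admissible for every $\varepsilon$. Take the $\varepsilon$ of Theorem \ref{fill}.

A geodesic meridian of the knot in $T^2\times\{y=3\}\times\{\rho=0\}$ is a straight curve. Attach a disc along it by Proposition \ref{handle}, and call the result $(N,g)$.

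\medskip
\noindent{\bf Step 2.} \emph{Its fillings are balls.}
Let $e_y$ be the class of the $y$-circle, fix $\nu\ne0$ in the lattice of $T^2$, and put $\gamma_j=e_y+j\nu$. Let $\psi(y)$ increase from $0$ to $1$ on $[5,6]$ and be locally constant elsewhere. The shear $(z,y)\mapsto(z-j\psi(y)\nu,y)$ of $T^3$ takes $\gamma_j$ to $e_y$. It is the identity where $Q_0\times\R$ and the handle are attached. So the compactification of $N(\gamma_j)$ is diffeomorphic to that of $N(e_y)$.

The compactification of $Y(e_y)$ is $(T^2\times\bar D^2)\cup_{T^2\times I}(Q_0\times I)$, which is $Q_0\times I$. The handle is attached along a meridian in $\partial Q_0\times I$ with the product framing. Attaching a three-dimensional $2$-handle to a knot exterior along a meridian gives $\bar B^3$. Hence each $N(\gamma_j)$ compactifies to $\bar B^3\times I=\bar B^4$.

Fix an identification of the conformal boundary of $N$ with $\mathbb S^3$. Every diffeomorphism of $\mathbb S^3$ extends to $\bar B^4$ by Cerf's theorem \cite{Ce}. So all the diffeomorphisms above can be chosen to induce this one identification.

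\medskip
\noindent{\bf Step 3.} \emph{Conclusion.}
Write $g=\rho^{-2}(d\rho^2+h_\rho)$ near infinity. If $h$ is $C^\infty$-close to $h_0$, add $\chi(\rho/\rho_0)(h-h_0)$ to $h_\rho$, for a fixed small $\rho_0$. This changes $E$ by a small multiple of $\rho^2$, and distances by a factor close to $1$. As $E\in L^2$, admissibility is preserved.

Next let $A_h$ be the Schouten tensor of $h$, and add $\chi(\rho/\tau)(h-\rho^2A_h-h_\rho)$ to $h_\rho$. On $\{\rho\le2\tau\}$ the error is $O(\rho^2)$ uniformly in $\tau$, so its squared $L^2$ norm there is $O(\tau)$. By Lemma \ref{far}, the metric is $\varepsilon$-admissible for small $\tau$. It now agrees to second order with the Fefferman--Graham expansion \cite{FG}, so $E=O(\rho^3)$.

Theorem \ref{fill} gives CCE metrics $g_j^+=g_{\gamma_j}$ on $B^4$ with conformal infinity $[h]$, and they satisfy (1) and (2). The invariant $\inf v$ is positive and tends to $0$, so a subsequence is pairwise non-isometric.

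Suppose that $\bar g_j=\rho_j^2g_j^+$ converged in $C^3$. The function $u=1/\rho_j$ solves $6\triangle_{\bar g_j}u-R_{\bar g_j}u=12u^3$ and blows up at the boundary. Let $d$ be the $\bar g_j$-distance to the boundary. The Keller--Osserman estimate gives $u\le C/d$. For $C$ large, $\frac12(1/d-C)$ is a subsolution where it is positive. Together with the Harnack inequality this gives $u\ge c/d$. So the $g_j^+$ would be uniformly bi-Lipschitz to the hyperbolic metric, contradicting (1). This proves (3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
\noindent{\bf Step 1.} \emph{A manifold of finite volume.}
Let $b=dx^2+dy^2+dz^2$ on $(\R/2\pi\Z)^3$. Take the disjoint union of two manifolds. The first is $(0,\infty)\times T^3$ with metric $\rho^{-2}(d\rho^2+b)$. The second is the black hole over the flat $(y,z)$-torus, with angular variable $x$, truncated at $r_1$.

Choose $\Lambda$ for the first manifold and take $\varepsilon$ from Theorem \ref{fill}. For large $r_1$ the union is $\varepsilon$-admissible, by \eqref{trunc} and Lemma \ref{model}. Both conformal infinities are $(T^3,[b])$, and their $x$-circles are straight. Join one such circle from each by an annulus, using Proposition \ref{handle}.

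The result $N$ is connected and oriented, and translation in $x$ acts on it isometrically. The action is free except on the fixed torus $\{r=r_0\}$ of the black hole. On the conformal infinity $\partial_x$ is orthogonal to the level sets of $x$. Dividing a boundary metric by $|\partial_x|^2$ therefore puts it in the form $g_B+dx^2$, where $B=T^2\#T^2$. Proposition \ref{close} now gives an $\varepsilon$-admissible manifold $\hat N$ of finite volume, with one or two cusps.

\medskip
\noindent{\bf Step 2.} \emph{The fillings $\hat N(e_y+2je_x)$ are all diffeomorphic.}
It suffices to find a diffeomorphism of $N$ that is the identity near the conformal infinity and equals $(x,y,z)\mapsto(x+2y,y,z)$ on the cusp.

In the orbit space of $N$, join the cusp to the fixed torus by an arc. Let $N_*\subset N$ be the preimage of a regular neighborhood of the cusp and the arc. It is the cusp with a $2$-handle attached along an orbit. Its boundary is
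$$
\partial N_*=(T^2_*\times S^1)\cup(\partial T^2_*\times\bar D^2),
$$
where $T^2_*$ is the $(y,z)$-torus minus a disc, and the circle rotates the second factors.

Extend $y$ to an invariant circle-valued function $f$ on $N_*$, and define $\Phi(p)=f(p)\cdot p$. On the cusp, $\Phi^2$ is the required shear. Homotopic invariant functions give isotopic diffeomorphisms. On $T^2_*$, the function $f$ is homotopic to one that vanishes outside a strip around a properly embedded arc and winds once across the strip. The preimage of that arc in $\partial N_*$ is a $2$-sphere, on which the circle acts by rotation.

So $\Phi|_{\partial N_*}$ is isotopic to a twist along this sphere. Since $\pi_1(SO(3))=\Z/2$, the restriction of $\Phi^2$ to $\partial N_*$ is isotopic to the identity. Using this isotopy in a collar of $\partial N_*$, we extend $\Phi^2$ by the identity over the rest of $N$.

\medskip
\noindent{\bf Step 3.} \emph{Conclusion.}
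Let $W=\hat N(e_y)$. By Step 2 and Theorem \ref{fill}, for large $j$ the filling along $e_y+2je_x$ gives a metric $g_j$ on $W$ with $Ric=-3g_j$. By part (3) of that theorem, $\vol(g_j)$ is smaller than $\vol(g_\infty)$ and tends to it. So the volumes increase strictly along a subsequence.

Since $L>0$, the metric $g_j$ has no infinitesimal Einstein deformations. It is therefore isolated in the moduli space \cite[Chapter 12]{Be}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
At a metric with $Ric=-3g$ in dimension $n$, the normalized functional equals $-3n\vol(g)^{2/n}$. For $n=4$ use Theorem \ref{closed}. For $n\ge6$ take the product of $(W,g_j)$ with a closed hyperbolic $(n-4)$-manifold, scaled so that $Ric=-3g$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOS} C. A. Alvarado, T. Ozuch and D. A. Santiago, \emph{Families of degenerating Poincar\'e--Einstein metrics on $\R^4$}, arXiv:2206.07993.

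\bibitem{An1} M. T. Anderson, \emph{Boundary regularity, uniqueness and non-uniqueness for AH Einstein metrics on 4-manifolds}, Adv. Math. 179 (2003).

\bibitem{An2} M. T. Anderson, \emph{Geometric aspects of the AdS/CFT correspondence}, IRMA Lect. Math. Theor. Phys. 8, Eur. Math. Soc., 2005.

\bibitem{An3} M. T. Anderson, \emph{Dehn filling and Einstein metrics in higher dimensions}, J. Differential Geom. 73 (2006).

\bibitem{An4} M. T. Anderson, \emph{Einstein metrics with prescribed conformal infinity on 4-manifolds}, Geom. Funct. Anal. 18 (2008).

\bibitem{An5} M. T. Anderson, \emph{A survey of Einstein metrics on 4-manifolds}, arXiv:0810.4830.

\bibitem{Ba} R. Bamler, \emph{Construction of Einstein metrics by generalized Dehn filling}, J. Eur. Math. Soc. 14 (2012).

\bibitem{BHW} N. Bergeron, F. Haglund and D. T. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011).

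\bibitem{Be} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bo} C. B\"ohm, \emph{Inhomogeneous Einstein metrics on low-dimensional spheres and other low-dimensional spaces}, Invent. Math. 134 (1998).

\bibitem{Ce} J. Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem{CG} S.-Y. A. Chang and Y. Ge, \emph{Compactness of conformally compact Einstein manifolds in dimension 4}, Adv. Math. 340 (2018).

\bibitem{CG2} S.-Y. A. Chang and Y. Ge, \emph{On the problem of filling by a Poincar\'e--Einstein metric in dimension 4}, arXiv:2509.18430.

\bibitem{CGQ} S.-Y. A. Chang, Y. Ge and J. Qing, \emph{Compactness of conformally compact Einstein 4-manifolds II}, Adv. Math. 373 (2020).

\bibitem{CMS} J. Cheeger, W. M\"uller and R. Schrader, \emph{On the curvature of piecewise flat spaces}, Comm. Math. Phys. 92 (1984).

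\bibitem{CT} J. Cheeger and G. Tian, \emph{Curvature and injectivity radius estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).

\bibitem{CDLS} P. T. Chru\'sciel, E. Delay, J. M. Lee and D. N. Skinner, \emph{Boundary regularity of conformally compact Einstein metrics}, J. Differential Geom. 69 (2005).

\bibitem{Cr} G. Craig, \emph{Dehn filling and asymptotically hyperbolic Einstein manifolds}, Comm. Anal. Geom. 14 (2006).

\bibitem{FG} C. Fefferman and C. R. Graham, \emph{The ambient metric}, Ann. of Math. Stud. 178, Princeton Univ. Press, 2012.

\bibitem{FP} J. Fine and B. Premoselli, \emph{Examples of compact Einstein four-manifolds with negative curvature}, J. Amer. Math. Soc. 33 (2020).

\bibitem{GPS} M. Gromov and I. Piatetski-Shapiro, \emph{Non-arithmetic groups in Lobachevsky spaces}, Publ. Math. IH\'ES 66 (1988).

\bibitem{HJ1} U. Hamenst\"adt and F. J\"ackel, \emph{Stability of Einstein metrics and effective hyperbolization in large Hempel distance}, preprint, 2022.

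\bibitem{HJ2} U. Hamenst\"adt and F. J\"ackel, \emph{Negatively curved Einstein metrics on Gromov--Thurston manifolds}, preprint, 2024.

\bibitem{Ko} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).

\bibitem{Le} J. M. Lee, \emph{Fredholm operators and Einstein metrics on conformally compact manifolds}, Mem. Amer. Math. Soc. 183 (2006).

\bibitem{LQS} G. Li, J. Qing and Y. Shi, \emph{Gap phenomena and curvature estimates for conformally compact Einstein manifolds}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem{LL} M. Li and H. Liu, \emph{Poincar\'e--Einstein 4-manifolds with cusps}, arXiv:2605.25462.

\bibitem{Lo} J. Loren, \emph{Sharp Yamabe bounds for spherical three-space forms via four-dimensional Poincar\'e--Einstein compactness}, arXiv:2610.18793.

\bibitem{MWYZ} L. Mazurowski, T. Wang, X. Yao and X. Zhou, \emph{A Poincar\'e--Einstein Liouville theorem and the Yamabe invariant of lens spaces}, arXiv:2611.08957.

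\bibitem{MP} R. Mazzeo and F. Pacard, \emph{Maskit combinations of Poincar\'e--Einstein metrics}, Adv. Math. 204 (2006).

\bibitem{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem{WZ} M. Wang and W. Ziller, \emph{Einstein metrics on principal torus bundles}, J. Differential Geom. 31 (1990).

\end{thebibliography}

\end{document}
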